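\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{remark}{\sc Remark}
\def\R{{\mathbb R}}
\def\div{\operatorname{div}}
\def\Def{\operatorname{Def}}
\def\id{{\rm Id}}
\def\E{{\mathcal E}}
\def\T{{\mathcal T}}
\def\cP{{\mathcal P}}
\def\bT{{\mathbf T}}
\def\bP{{\mathbf P}}
\def\bS{{\mathbb S}}
\def\X{{\mathcal X}}
\def\D{{\mathcal D}}
\def\cH{{\mathcal H}}
\def\N{{\mathcal N}}
\def\U{{\mathcal U}}
\def\cR{{\mathcal R}}
\def\G{{\mathcal G}}

\begin{document}
\title[Navier--Stokes inside a Koiter shell with inertia]
{The three-dimensional Navier--Stokes equations inside a nonlinear Koiter shell with inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a viscous incompressible fluid in three dimensions enclosed by an elastic shell with mass. The shell obeys the fully nonlinear Koiter model, moves in all three directions, and has neither damping nor rotational inertia. We prove local existence and uniqueness in Sobolev spaces, without loss of derivatives, for every initial configuration that satisfies the Legendre--Hadamard condition. The theorem holds for any stored energy depending on the two fundamental forms. Near a stress-free configuration, solutions of small energy exist for all time.
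\end{abstract}
\maketitle

\section{Introduction}
\subsection{The problem and its background}

This paper addresses existence and uniqueness for the Navier--Stokes equations in a three-dimensional region bounded by a nonlinear elastic shell with inertia. This is a basic model for capsules and other thin-walled bodies filled with fluid. Its difficulty is that the elastic operator is of fourth order in the direction normal to the moving surface and of second order in the tangential directions, and these directions are themselves unknown.

Most of the theory avoids this difficulty by allowing the wall to move in one prescribed direction only. Under that restriction, weak solutions were constructed for plates in \cite{CDEG}, for linear Koiter shells in \cite{LR}, and for nonlinear Koiter shells in \cite{MS}; see \cite{MiR} for slip conditions. Strong solutions in two dimensions are studied in \cite{BdV,GH} for damped beams and in \cite{BT,Liu} for undamped ones. In three dimensions, strong solutions for an undamped shell of this restricted type were obtained only recently, by Breit, Mensah, Schwarzacher and Su \cite{BMSS}.

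Much less is known when the displacement is unrestricted. Weak solutions for a beam in a planar fluid are constructed in \cite{KSS}. Cheng, Coutand and Shkoller \cite{CCS} proved local well-posedness for a massless fluid shell with Willmore energy. Cheng and Shkoller \cite{CS} treated the nonlinear Koiter shell, but in three dimensions their shell has no inertia either. To our knowledge, the three-dimensional problem with inertia has remained open, even for short times and smooth data. It is the problem solved here.

Let $\Omega\subset\R^3$ be a smooth bounded domain with connected boundary $\Gamma$ and outward unit normal $N$. The shell has mass measure $d\mu=\rho\,dS$ on $\Gamma$, where $\rho>0$ is smooth. Its position is an embedding $\eta(t):\Gamma\to\R^3$, which bounds a domain $\Omega(t)$ and has outward unit normal $n$ and fundamental forms
\[
g_{\alpha\beta}=\eta_{,\alpha}\cdot\eta_{,\beta},\qquad b_{\alpha\beta}=n\cdot\eta_{,\alpha\beta}.
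\]
The elastic energy is
\[
\E(\eta)=\int_\Gamma W(y,g,b)\,d\mu ,
\]
where $W$ is smooth for $g$ positive definite and $b$ symmetric. The main example is Koiter's energy \cite{Ko,Ci},
\begin{equation}\label{koiter}
\rho W=\frac{\varepsilon}{8}\,\mathbb C(g-\bar g,g-\bar g)+\frac{\varepsilon^3}{6}\,\mathbb C(b-\bar b,b-\bar b).
\end{equation}
Here $\bar g,\bar b$ are the fundamental forms of $\Gamma$, $2\varepsilon$ is the thickness, and $\mathbb C$ is a positive definite elasticity tensor. Let $\E'$ be the gradient of $\E$ in $L^2(\mu)$. The velocity $\mathfrak u$, the pressure $\mathfrak p$ and $\eta$ are to satisfy
\begin{subequations}\label{euler}
\begin{alignat}{2}
\mathfrak u_t+\mathfrak u\cdot\nabla\mathfrak u-\nu\Delta\mathfrak u+\nabla\mathfrak p&=0,\qquad \div\mathfrak u=0&&\quad\text{in }\Omega(t),\\
\eta_t&=\mathfrak u\circ\eta&&\quad\text{on }\Gamma,\\
\rho\big(\eta_{tt}+\E'(\eta)\big)&=-\mathcal J\,[(\nu\Def\mathfrak u-\mathfrak p\,\id)\circ\eta]\,n&&\quad\text{on }\Gamma,
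\end{alignat}
\end{subequations}
with given initial values of $\eta$ and $\mathfrak u$. The constant $\nu>0$ is the viscosity, $\Def\mathfrak u=\nabla\mathfrak u+\nabla\mathfrak u^T$, and $\mathcal J$ is the ratio of the deformed area element to $dS$.

Our starting point is the central idea of \cite{CCS}. There the motion of the boundary is factored into a height function and a tangential reparameterization. Bending regularizes only the first factor, and the estimates close because the \emph{shape} is measured in a better space than the \emph{parameterization}. We use this principle in the invariant form
\begin{equation}\label{principle}
\eta\in H^{s+1}(\Gamma),\qquad b\in H^s(\Gamma),
\end{equation}
in which $b$ has one more derivative than its definition provides. We also take from \cite{CCS} the use of an artificial viscosity on the boundary.

Without inertia, the extra regularity of the shape is read off from the balance of tractions, which is an elliptic equation. With inertia this is not possible, since $\eta_{tt}$ is as rough as the bending force, and (\ref{principle}) has to be propagated from the data. Differentiating the shell equation $s$ times produces commutators containing $s+3$ derivatives of $\eta$. We therefore differentiate with an operator $\T$ built from the solution. It preserves the splitting into normal and tangential components to two orders, and its principal symbol Poisson commutes with the symbol of the bending operator. What remains of the commutator is either bounded, or normal to the shell and removable by integration by parts in time. The unknown $\T\eta$ is in the spirit of Alinhac's good unknown \cite{Al}, and the role of the Poisson bracket is familiar from Schr\"odinger equations with variable coefficients \cite{Doi}.

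\subsection{Outline of the paper}
In Section \ref{s:form} we define strong ellipticity for the shell and transfer (\ref{euler}) to $\Omega$. Section \ref{s:not} fixes the notation. We measure the fluid velocity in conormal Sobolev spaces, as Masmoudi and Rousset \cite{MR} do for free surfaces, and this makes higher-order compatibility conditions unnecessary. The theorems are stated in Section \ref{s:main}.

Section \ref{s:prelim} contains preliminary results, the main one being the commutator identity of Lemma \ref{l:comm}. Section \ref{s:lin} solves a linearized problem and then a nonlinear problem with artificial viscosity $\kappa$. Section \ref{s:energy} proves an energy inequality. It is used in Section \ref{s:kappa} for estimates independent of $\kappa$, and in Section \ref{s:uniq} for uniqueness. Global solutions are obtained in Section \ref{s:global}. The initial data are smoothed in Appendix \ref{s:data}.

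\section{Formulation on the reference domain}\label{s:form}
\subsection{Variations of the shell energy}
Commas and $\nabla_0$ denote covariant derivatives for the fixed metric of $\Gamma$, and $\langle\cdot,\cdot\rangle$ is the inner product of $L^2(\mu)$. Set $\Upsilon^\gamma_{\alpha\beta}=g^{\gamma\tau}\eta_{,\tau}\cdot\eta_{,\alpha\beta}$. Let dots denote derivatives along $\eta+\sigma\phi$ at $\sigma=0$. Differentiating $|n|^2=1$ and $n\cdot\eta_{,\gamma}=0$ twice gives $\dot n=-g^{\gamma\tau}(n\cdot\phi_{,\gamma})\eta_{,\tau}$ and
\begin{equation}\label{var}
\begin{aligned}
\dot g_{\alpha\beta}&=\eta_{,\alpha}\cdot\phi_{,\beta}+\eta_{,\beta}\cdot\phi_{,\alpha},&
\ddot g_{\alpha\beta}&=2\phi_{,\alpha}\cdot\phi_{,\beta},\\
\dot b_{\alpha\beta}&=n\cdot(\phi_{,\alpha\beta}-\Upsilon^\gamma_{\alpha\beta}\phi_{,\gamma}),&
\ddot b_{\alpha\beta}&=2\dot n\cdot(\phi_{,\alpha\beta}-\Upsilon^\gamma_{\alpha\beta}\phi_{,\gamma})-|\dot n|^2b_{\alpha\beta}.
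\end{aligned}
\end{equation}
Thus $\E'(\eta)$ and its linearization $L=L_\eta$, which is symmetric, are given by
\begin{align}
\langle\E'(\eta),\phi\rangle&=\int_\Gamma(W_g:\dot g+W_b:\dot b)\,d\mu,\label{first}\\
\langle L\phi,\phi\rangle&=\int_\Gamma\big(D^2W[(\dot g,\dot b),(\dot g,\dot b)]+W_g:\ddot g+W_b:\ddot b\big)\,d\mu,\label{second}
\end{align}
where $D^2W$ is the Hessian in $(g,b)$.

For a covector $\zeta$, a tangent vector $\xi$ and $\lambda\in\R$, put
\begin{gather*}
\hat g=\zeta\otimes g\xi+g\xi\otimes\zeta,\qquad
\hat b=\lambda\,\zeta\otimes\zeta+\zeta\otimes b\xi+b\xi\otimes\zeta,\\
\mathfrak q=D^2W[(\hat g,\hat b),(\hat g,\hat b)]+2W_g(\zeta,\zeta)\,g(\xi,\xi)+2W_b(\zeta,\zeta)\big(b(\xi,\xi)+\lambda\zeta(\xi)\big).
\end{gather*}

\begin{definition}
A $C^2$ immersion $\eta$ is \emph{strongly elliptic} if $\mathfrak q>0$ at every point of $\Gamma$, for all $\zeta\neq0$ and $(\xi,\lambda)\neq0$.
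\end{definition}

This is the Legendre--Hadamard condition for $\E$. Taking $\xi=0$ shows that it implies
\begin{equation}\label{symbol}
\mathsf a(\zeta):=W_{bb}(\zeta\otimes\zeta,\zeta\otimes\zeta)>0\qquad(\zeta\ne0).
\end{equation}

\begin{remark}\label{r:ell}
If $W_g=W_b=0$ and $D^2W$ is positive definite, then $\eta$ is strongly elliptic, because $(\hat g,\hat b)=0$ forces $(\xi,\lambda)=0$. For (\ref{koiter}), the condition therefore holds whenever $(g,b)$ is uniformly close to $(\bar g,\bar b)$. This is true for every thickness and every reference shape.
\end{remark}

\subsection{The equations in $\Omega$}
Let $(y,z)$ be collar coordinates near $\Gamma$, with $z$ the distance to $\Gamma$. Let $E_0$ be the extension operator from $\Gamma$ to $\Omega$ obtained by patching the operators $e^{-z\sqrt{1-\Delta_y}}$ in boundary charts with smooth cutoffs. Set $E\psi=l_\psi+E_0(\psi-l_\psi|_\Gamma)$, where $l_\psi$ is the affine function closest to $\psi$ in $L^2(\Gamma)$. Then $E$ reproduces affine functions.

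Fix a strongly elliptic $\eta_\circ\in H^4(\Gamma)$ which is the trace of an orientation-preserving embedding of $\overline\Omega$ of class $H^3$. If $\Phi_*$ is smooth and close enough to that embedding in $H^3$, then
\[
\Phi=\Phi_*+E(\eta-\Phi_*|_\Gamma)
\]
is an embedding when $\eta=\eta_\circ$. Fix such a $\Phi_*$. Then fix $\delta>0$ so small that, on the ball
\[
\U=\{\eta:\ \|\eta-\eta_\circ\|_{H^4(\Gamma)}\le4\delta\},
\]
the maps $\Phi$ are uniformly bi-Lipschitz and $\eta$ is uniformly strongly elliptic. Define
\begin{gather*}
a=(\nabla\Phi)^{-1},\qquad J=\det\nabla\Phi,\qquad A=Ja,\qquad \div_Au=A^k_i\partial_ku^i,\\
D_\Phi u=\nabla u\,a+(\nabla u\,a)^T,\qquad \bS=\bS_\Phi(u,q)=(\nu D_\Phi u-q\,\id)A^T .
\end{gather*}
By the Piola identity $\partial_kA^k_i=0$, we have $\div_Au=\div(Au)$. In terms of $u=\mathfrak u\circ\Phi$, $q=\mathfrak p\circ\Phi$, $v=u|_\Gamma$ and $B=A(u-\Phi_t)$, problem (\ref{euler}) becomes
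\begin{subequations}\label{ale}
\begin{alignat}{2}
Ju_t+B\cdot\nabla u-\div\bS&=0&&\qquad\text{in }\Omega,\label{ale.a}\\
\div_Au&=0&&\qquad\text{in }\Omega,\label{ale.b}\\
v_t+\E'(\eta)+\rho^{-1}\bS N&=0&&\qquad\text{on }\Gamma,\label{ale.c}\\
\eta_t&=v&&\qquad\text{on }\Gamma,\\
(\eta,u)&=(\eta_0,u_0)&&\qquad\text{at }t=0.
\end{alignat}
\end{subequations}

\section{Notation and conventions}\label{s:not}
Throughout, $s\ge8$ is a fixed multiple of $4$.

Let $\Lambda^2=1+\nabla_0^*\nabla_0$, with the adjoint taken in $L^2(\mu)$. The norm of $H^\sigma(\Gamma)$ is $|\psi|_\sigma=\|\Lambda^\sigma\psi\|_{L^2(\mu)}$. For a function on $\Omega$, this symbol refers to the trace. We write $\|\cdot\|_0$ for the norm of $L^2(\Omega)$ and $\|\cdot\|_*$ for that of the dual space $H^1(\Omega)'$.

Fix finitely many smooth vector fields $Z_i$ which generate, over $C^\infty(\overline\Omega)$, the vector fields tangent to $\Gamma$. Let $Z^\alpha$ denote a product of $|\alpha|$ of them. The conormal space $H^{j,k}$ has the norm
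\[
\|u\|_{j,k}=\sum_{|\alpha|\le k}\|Z^\alpha u\|_{H^j(\Omega)} .
\]
The following elementary facts are used without comment. The commutator $[Z_i,\partial_l]$ is a smooth vector field. Integration by parts in $Z_i$ produces no boundary term. Finally, $\|u\|_{j,k+1}\le C\|u\|_{j+1,k}$ and $|u|_{k+1/2}\le C\|u\|_{1,k}$.

The size of a state $(\eta,u)$ is
\[
\N(\eta,u)=|\eta|_{s+1}+|b|_s+|v|_s+\|u\|_{0,s}+\|u\|_{1,s-2}.
\]
For an artificial viscosity $\kappa\in[0,1]$, with $\kappa=0$ in problem (\ref{ale}), we set
\begin{gather*}
\X_k=\|u_t\|_{0,k}+\|u\|_{2,k}+\|q\|_{1,k}+|v_t|_k+\kappa|v|_{k+6},\qquad \X=\X_{s-2},\\
\|\Psi\|_\kappa=\|\Psi\|_{H^1(\Omega)}+\sqrt\kappa\,|\Psi|_3,\qquad [\phi]_n=|\phi|_1+|n\cdot\phi|_2 .
\end{gather*}
We abbreviate $L^p(0,T;Y)$ to $L^pY$, and similarly for Sobolev spaces in time. Local estimates are made with $T\le1$. Constants may depend on $s,\nu,\rho,W,\Omega,\Phi_*$ and $\U$. They do not depend on $\kappa$ unless this is stated.

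\section{The main theorems}\label{s:main}

\begin{theorem}\label{t:local}
For every $R>0$ there are $T>0$ and $C$ with the following property. Suppose that
\begin{equation}\label{data}
|\eta_0-\eta_\circ|_4\le\delta,\qquad \N(\eta_0,u_0)\le R,\qquad \div_{A(0)}u_0=0.
\end{equation}
Then (\ref{ale}) has a solution on $[0,T]$ with $\eta(t)\in\U$ and
\begin{equation}\label{main}
\sup_{0\le t\le T}\N(\eta,u)^2+\int_0^T\big(\|u\|_{1,s}^2+\X^2\big)\,dt\le C.
\end{equation}
It is the only solution with values in $\U$ for which the left-hand side is finite. For two solutions whose data satisfy (\ref{data}), the quantity
\[
e=\|u-\tilde u\|_0+|v-\tilde v|_0+[\eta-\tilde\eta]_n
\]
satisfies $e(t)\le Ce(0)$ on $[0,T]$.
\end{theorem}

One may take $\eta_\circ=\eta_0$, so the first condition in (\ref{data}) is no smallness assumption. Every divergence-free $\mathfrak u_0\in H^{s+1/2}(\Omega(0))$ is allowed, and the initial velocity of the shell is its trace. There is no further compatibility condition, and no relation between the thickness and the viscosity.

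The total energy is
\[
E_{\rm tot}=\frac12\int_\Omega J|u|^2\,dx+\frac12|v|_0^2+\E(\eta).
\]
If $\Phi_*=\id$, then $\Phi=E\eta$, and (\ref{ale}) is invariant under time-independent rigid motions $O$ of $\R^3$.

\begin{theorem}\label{t:global}
Assume that $W\ge0$, that $W(y,\cdot,\cdot)$ vanishes exactly at $(\bar g,\bar b)(y)$, and that $D^2W$ is positive definite there. This holds for (\ref{koiter}). Take $\Phi_*=\id$ and $\eta_\circ=\id$.

For every $R>0$ there is $\epsilon_0>0$ such that, if (\ref{data}) holds and $E_{\rm tot}(0)\le\epsilon_0$, the solution exists for all $t\ge0$. Moreover, there are rigid motions $O(t)$ such that $O(t)\eta(t)\in\U$, and the size $\N$ of the moved state is bounded uniformly in $t$.
\end{theorem}

\begin{remark}
The form $\mathfrak q$ is the second derivative at $\sigma=0$ of
\[
W\big(y,F^TgF,\ F^TbF+\sigma\lambda(\det F)\,\zeta\otimes\zeta\big),\qquad F=\id+\sigma\,\xi\otimes\zeta .
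\]
For the area this derivative is zero. For the Willmore energy it is a positive multiple of $\lambda^2|\zeta|_g^4$. Theorem \ref{t:local} therefore also covers a strongly elliptic membrane with Willmore bending, as in models of red blood cells. It does not cover the fluid shell of \cite{CCS} with inertia added, which has no resistance to shear.
\end{remark}

\section{Preliminary results}\label{s:prelim}
In Sections \ref{s:prelim}--\ref{s:energy} we assume that
\begin{equation}\label{M}
\eta(t)\in\U,\qquad |\eta|_{s+1/2}+|\eta_t|_{s-1/2}\le M,
\end{equation}
and constants may depend on $M$. In particular, $\eta$ is bounded in $C^{s-1}(\Gamma)$ and $\eta_t$ in $C^{s-2}(\Gamma)$, while $\Phi$ is bounded in $H^{s+1}(\Omega)$ and $\Phi_t$ in $H^s(\Omega)$.

\subsection{Products}
In the collar, $H^1\subset L^\infty_zL^2_y$ and $H^{0,2}\subset L^2_zL^\infty_y$. Away from $\Gamma$, $H^{0,2}$ is $H^2$. Hence
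\begin{equation}\label{basic}
\|f\|_{L^\infty}\le C\|f\|_{1,2},\qquad \|fw\|_0\le C\|f\|_{H^1}\|w\|_{0,2}.
\end{equation}
It follows that elements of $H^{1,2}$ are multipliers on $L^2$, $H^1$ and $(H^1)'$. By Plancherel's theorem, $E:H^\sigma(\Gamma)\to H^{\sigma+1/2}(\Omega)$ is bounded for $\sigma\ge0$, and $\nabla^jE\psi$ is bounded in $L^\infty_zL^2_y$ by $C|\psi|_j$. Thus
\begin{equation}\label{ext}
|\nabla^jE\psi|_0\le C|\psi|_j,\qquad \|w\,\nabla^jE\psi\|_0\le C|\psi|_j\|w\|_{0,2}.
\end{equation}

\begin{lemma}\label{l:prod}
Let $m\ge4$ and $|\alpha|+|\beta|\le k\le m$. Put $k'=k$ if $|\alpha|=0$, and $k'=k-1$ otherwise. Then, for $j=0,1$ and $v=u|_\Gamma$,
\begin{align*}
\|Z^\alpha f\,Z^\beta u\|_{H^j}&\le C\|f\|_{1,m}\|u\|_{j,k'},\\
\|Z^\alpha f\,\partial_tZ^\beta\nabla u\|_*&\le C\|f\|_{1,m}\big(\|u_t\|_{0,k'}+|v_t|_{k'}\big).
\end{align*}
\end{lemma}
\begin{proof}
If $|\alpha|\le m-2$, then $Z^\alpha f\in H^{1,2}$ is a multiplier. Otherwise $Z^\alpha f\in H^1$ and $|\beta|+2\le k-1$, and we apply (\ref{basic}) with the two extra derivatives on $u$. For the second estimate, first pair with $\psi\in H^1$ and integrate $\nabla$ by parts.
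\end{proof}

In particular, $H^{1,k}$ is an algebra for $k\ge4$, and
\begin{equation}\label{conv}
\|B\cdot\nabla u\|_{0,k}\le C\big(\|B\|_{1,2}\|u\|_{1,k}+\|B\|_{1,k}\|u\|_{1,k-1}\big).
\end{equation}
Let $d=G^k_i\partial_ku^i$ for a matrix field $G$. The same integration by parts gives
\begin{equation}\label{dest}
\begin{gathered}
\|d\|_*\le C\|G\|_0\|u\|_{1,2},\qquad \|d\|_0\le C\|G\|_0\|u\|_{2,2},\\
\|d_t\|_*\le C\|G_t\|_0\|u\|_{1,2}+C\,\mathfrak m(G)\big(\|u_t\|_{0,2}+|v_t|_2\big),
\end{gathered}
\end{equation}
where
\[
\mathfrak m(G)=\sum_i\|\partial_kG^k_i\|_0+|G|_0+\sup_{\|w\|_{0,2}=1}\|wG\|_0 .
\]

\subsection{Lifting the divergence}
We use the classical theory of the Stokes system
\[
-\Delta w+\nabla\pi=F,\qquad \div w=d,\qquad w|_\Gamma=\psi,
\]
in a bounded $C^3$ domain \cite[Chapter IV]{Ga}. If $\int d=\int_\Gamma\psi\cdot N\,dS$, there is a solution, unique up to a constant in $\pi$, and for $j=0,1$
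\begin{equation}\label{stokes}
\|w\|_{H^{j+1}}+\|\pi\|_{H^j/\R}\le C\big(\|F\|_{H^{j-1}}+\|d\|_{H^j}+|\psi|_{j+1/2}\big).
\end{equation}
Under (\ref{M}), this estimate and Korn's inequality hold uniformly on the domains $\Phi(t,\Omega)$.

\begin{lemma}\label{l:lift}
There is a linear operator $\cR=\cR(d,r)$ with
\[
\div_A\cR=d,\qquad \cR|_\Gamma=r+cA^{-1}N,\qquad c=c(t)\in\R,
\]
such that, for $j=0,1$,
\begin{gather*}
\|\cR\|_{H^{j+1}}\le C\big(\|d\|_{H^j}+|r|_{j+1/2}\big),\qquad \|\cR\|_0+|c|\le C\big(\|d\|_*+|r|_0\big),\\
\|\partial_t\cR\|_0+|c_t|\le C\big(\|d\|_*+\|d_t\|_*+|r|_0+|r_t|_0\big).
\end{gather*}
\end{lemma}
\begin{proof}
Solve the Stokes system in $\Omega$ with $F=0$ and $\psi=Ar+cN$, where $c$ is determined by the flux condition. Set $\cR=A^{-1}w$. The first bound is (\ref{stokes}).

Let $(w',\pi')$ solve the Stokes system with force $w$, zero divergence, zero boundary values and $\int\pi'=0$. Since $\int\nabla w:\nabla w'=0$,
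\[
\|w\|_0^2=-\int_\Omega\pi'd+\int_\Gamma(\pi'N-\partial_Nw')\cdot\psi\,dS\le C\|w\|_0\big(\|d\|_*+|\psi|_0\big).
\]
This is the second bound. Applying it to $w_t$ gives the third.
\end{proof}

\subsection{The second variation}

\begin{lemma}\label{l:L}
There are differential operators $L_j$ of order $j$ such that
\begin{equation}\label{structure}
L=nL_4n^T+nL_3+L_3^*n^T+L_2,
\end{equation}
where $L_4$ is scalar with principal symbol $\mathsf a$. Moreover,
\begin{gather}
|\langle L\phi,\psi\rangle|\le C[\phi]_n[\psi]_n,\qquad \langle L\phi,\phi\rangle\ge C^{-1}[\phi]_n^2-C|\phi|_0^2,\label{garding}\\
\Big|\big\langle L\phi,\phi_t+(n_t\cdot\phi)n\big\rangle-\frac12\frac d{dt}\langle L\phi,\phi\rangle\Big|\le C[\phi]_n^2.\label{coriolis}
\end{gather}
\end{lemma}
\begin{proof}
In (\ref{second}), integrate the term $2W_b^{\alpha\beta}\dot n\cdot\phi_{,\alpha\beta}$ by parts once. The field $\dot n$ depends on $\phi$ only through $n\cdot\nabla_0\phi$, so second derivatives of $\phi$ now occur only in $n\cdot\nabla_0^2\phi$. This differs from $\nabla_0^2(n\cdot\phi)$ by a linear function of $\mathrm j\phi=(\phi,\nabla_0\phi)$. Therefore $\langle L\phi,\psi\rangle=\mathfrak a(\phi,n\cdot\phi;\psi,n\cdot\psi)$, where
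\begin{multline*}
\mathfrak a(\phi,f;\psi,k)=\int_\Gamma\Big[W_{bb}(\nabla_0^2f,\nabla_0^2k)+\mathsf c_1(\nabla_0^2f,\mathrm j\psi)\\
+\mathsf c_1(\nabla_0^2k,\mathrm j\phi)+\mathsf c_2(\mathrm j\phi,\mathrm j\psi)\Big]d\mu
\end{multline*}
is a symmetric form whose coefficients involve at most three derivatives of $\eta$. This proves (\ref{structure}) and the upper bound in (\ref{garding}).

Let $f=n\cdot\phi$. The normal component of $\phi_t+(n_t\cdot\phi)n$ is $f_t$. So the pairing in (\ref{coriolis}) equals
\[
\mathfrak a(\phi,f;\phi_t,f_t)+\mathfrak a\big(\phi,f;(n_t\cdot\phi)n,0\big).
\]
The coefficients of $\mathfrak a$ have bounded time derivatives, and (\ref{coriolis}) follows.

For the lower bound, write $\phi=fn+\xi^\gamma\eta_{,\gamma}$. Modulo terms bounded pointwise by $C(|f|+|\nabla_0f|+|\xi|)$, we have $\dot n=0$, $\phi_{,\alpha}=\xi^\gamma_{,\alpha}\eta_{,\gamma}$, and
\begin{gather*}
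\dot g_{\alpha\beta}=g_{\alpha\gamma}\xi^\gamma_{,\beta}+g_{\beta\gamma}\xi^\gamma_{,\alpha},\qquad
\dot b_{\alpha\beta}=f_{,\alpha\beta}+b_{\alpha\gamma}\xi^\gamma_{,\beta}+b_{\beta\gamma}\xi^\gamma_{,\alpha},\\
\dot n_{,\beta}=-g^{\gamma\tau}(f_{,\gamma\beta}+b_{\gamma\sigma}\xi^\sigma_{,\beta})\eta_{,\tau}.
\end{gather*}
Up to an error $C(|f|_2+|\xi|_1)(|f|_1+|\xi|_0)$, the expression $\langle L\phi,\phi\rangle$ is thus the integral of a real quadratic form in $(\nabla_0\xi,\nabla_0^2f)$. The value of that form at $(\xi\otimes\zeta,\lambda\zeta\otimes\zeta)$ is $\mathfrak q$.

For constant coefficients, Plancherel's theorem turns the integral into that of the Hermitian extension of $\mathfrak q$ at $(\hat\xi,i\hat f)$. This is at least $C^{-1}(|\zeta|^2|\hat\xi|^2+|\zeta|^4|\hat f|^2)$. A fine partition of unity and interpolation complete the proof, as for G\aa rding's inequality.
\end{proof}

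\subsection{A derivative adapted to the shell}
Let $p^{\alpha_1\dots\alpha_s}$ be the symmetric tensor of the polynomial $\mathsf a(\zeta)^{s/4}$. With $(x\otimes y)w=x\,(y\cdot w)$, define
\begin{equation}\label{T}
\begin{aligned}
\cP\psi&=p^{\alpha_1\dots\alpha_s}\psi_{,\alpha_1\dots\alpha_s},\\
\T\psi&=\cP\psi+s\,p^{\alpha_1\dots\alpha_s}\,(n\otimes n_{,\alpha_1}-n_{,\alpha_1}\otimes n)\,\psi_{,\alpha_2\dots\alpha_s}.
\end{aligned}
\end{equation}
The coefficients are smooth functions of $(y,\nabla_0\eta,\nabla_0^2\eta)$. They are bounded in $C^5$, and their time derivatives are bounded in $C^4$. By (\ref{symbol}) both operators are elliptic, so
\begin{equation}\label{Tell}
|\psi|_{s+j}\le C\big(|\T\psi|_j+|\psi|_{s+j-1}\big),\qquad j=0,1,2,3.
\end{equation}
The next lemma identifies the energy norm of $\T\eta$ with the regularity (\ref{principle}).

\begin{lemma}\label{l:shape}
We have $|\nabla_0^sb-n\cdot\nabla_0^{s+2}\eta|_0\le C|\eta|_{s+1}$, and the three quantities
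\[
1+|\eta|_{s+1}+|b|_s,\qquad 1+[\T\eta]_n,\qquad 1+[\Lambda^s\eta]_n
\]
are comparable.
\end{lemma}
\begin{proof}
Apply the Leibniz rule to $b=n\cdot\nabla_0^2\eta$. In every term except $n\cdot\nabla_0^{s+2}\eta$, one factor has at most $s+1$ derivatives of $\eta$ and the others are bounded. This gives the first claim. In the same way,
\[
|\cP b-\nabla_0^2(n\cdot\T\eta)|_0\le C|\eta|_{s+1}.
\]
Now use the ellipticity of $\cP$ and (\ref{Tell}). The argument for $\Lambda^s$ is identical.
\end{proof}

\begin{lemma}\label{l:comm}
For $\eta\in H^{s+4}(\Gamma)$,
\begin{equation}\label{comm}
\T\E'(\eta)=L(\T\eta)+\beta n+\G_1,
\end{equation}
where $|\G_1|_0\le C(1+[\T\eta]_n)$, and the scalar $\beta$ satisfies
\[
|\beta|_{-2}\le C,\qquad |\beta|_{-1}\le C|\eta|_{s+1},\qquad |\beta_t|_{-2}\le C(1+|\eta_t|_s).
\]
\end{lemma}
\begin{proof}
The identities below are pointwise identities in the derivatives of $\eta$, so we may derive them for smooth $\eta$. Let $\Pi=\id-n\otimes n$, and let $O_k$ stand for any differential operator of order at most $k$.

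\noindent{\bf Step 1.} Let $\mathcal K$ be the space of matrix operators of order at most $s+2$ whose symbol $\sigma$ of order $s+2$ satisfies $\Pi\sigma\Pi=0$. It contains all operators $nO_{s+2}$, $O_{s+2}n^T$ and $O_{s+1}$. We claim that $[\T,L]\in\mathcal K$.

Since $n\cdot n_{,\alpha}=0$, the Leibniz rule gives the operator identities
\[
\T n=n\cP+O_{s-2},\qquad n^T\T=\cP n^T+O_{s-2}.
\]
The principal symbols of $\cP$ and $L_4$ are $\mathsf a^{s/4}$ and $\mathsf a$. Their Poisson bracket vanishes, so $[\cP,L_4]=O_{s+2}$. For the four terms of (\ref{structure}) we find
\begin{align*}
[\T,nL_4n^T]&=n[\cP,L_4]n^T+O_{s+2}n^T+nO_{s+2},\\
[\T,nL_3]&=n(\cP L_3-L_3\T)+O_{s+1},\\
[\T,L_3^*n^T]&=(\T L_3^*-L_3^*\cP)n^T+O_{s+1},\\
[\T,L_2]&=O_{s+1}.
\end{align*}
The two operators in parentheses have order at most $s+2$, because $\T$ and $\cP$ have the same scalar principal symbol. This proves the claim.

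\noindent{\bf Step 2.} Work in a chart. Say that a monomial
\[
c(y,\partial\eta,\partial^2\eta)\prod_l\partial^{2+i_l}\eta,\qquad i_l\ge1,
\]
has weight $\sum i_l$. Differentiation raises the weight by at most one. By (\ref{first}), $\E'(\eta)$ is a sum of monomials of weight at most $2$. Hence the coefficient of $\partial^j$ in $L$ has weight at most $4-j$. Also, $\T\eta$ has weight at most $s-2$. Therefore
\[
\G(\eta):=\T\E'(\eta)-L(\T\eta)
\]
has weight at most $s+2$. If one factor of a monomial in $\G$ has $i_l\ge s$, the others have total weight at most $2$. So
\[
\G(\eta)=\sum_{s+2\le|\alpha|\le s+4}c_\alpha\,\partial^\alpha\eta+\G_0,
\]
where the matrices $c_\alpha$ involve at most four derivatives of $\eta$, and $\G_0$ involves at most $s+1$. In each monomial of $\G_0$, all factors but one have order at most $s/2+3\le s-1$ and are bounded. Thus $|\G_0|_0\le C(1+|\eta|_{s+1})$.

\noindent{\bf Step 3.} We identify the $c_\alpha$ by linearizing the map $\eta\mapsto\G(\eta)$. By Step 2, the linearization is $\sum c_\alpha\partial^\alpha+O_{s+1}$. By the definition of $\G$, it is also $[\T,L]+O_6$, where $O_6$ comes from varying the coefficients of $\T$ and $L$. Step 1 now shows that $c_\alpha=0$ for $|\alpha|>s+2$, and that $\Pi c_\alpha\Pi=0$ for $|\alpha|=s+2$. Consequently
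\[
\G=n\sum_{|\alpha|=s+2}n\cdot c_\alpha\partial^\alpha\eta+\sum_{|\alpha|=s+2}(\Pi c_\alpha n)\,(n\cdot\partial^\alpha\eta)+\G_0 .
\]
Patch these formulas with a partition of unity. Let $\beta$ be the first sum and $\G_1$ the remaining terms. Lemma \ref{l:shape} bounds $\G_1$. The bounds on $\beta$ hold because $n^Tc_\alpha$ and its time derivative are bounded in $C^2$.
\end{proof}

\section{The linearized and regularized problems}\label{s:lin}
\subsection{The linearized problem}
Let $\kappa>0$ and let $\eta$ be given. Consider the following system for $(u,q)$, with $v=u|_\Gamma$:
\begin{equation}\label{lin}
\begin{aligned}
Ju_t-\div\bS_\Phi(u,q)=F,\qquad \div_Au&=d&&\text{in }\Omega,\\
v_t+\kappa\Lambda^6v+\rho^{-1}\bS_\Phi(u,q)N&=G&&\text{on }\Gamma.
\end{aligned}
\end{equation}
The initial value $u_0$ satisfies $\div_{A(0)}u_0=d(0)$. Let $X_k(T)$ be the space of pairs $(u,q)$ with finite norm
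\[
\|(u,q)\|_{X_k}^2=\sup_{[0,T]}\big(\|u\|_{1,k}^2+\kappa|v|_{k+3}^2\big)+\int_0^T\X_k^2\,dt.
\]
The data are measured by
\[
\mathcal Y_k^2=\|u_0\|_{1,k}^2+\kappa|v_0|_{k+3}^2+\int_0^T\Big[\|F\|_{0,k}^2+|G|_k^2+\|d\|_{1,k}^2+\sum_{|\alpha|\le k}\|\partial_tZ^\alpha d\|_*^2\Big]dt.
\]

\begin{lemma}\label{l:lin}
Let $m\ge6$ and $0\le k\le m$, and suppose $\|\Phi\|_{W^{1,\infty}H^{m+2}}\le M$. If $\mathcal Y_k<\infty$, then (\ref{lin}) has a unique solution in $X_k(T)$, and
\begin{equation}\label{linest}
\|(u,q)\|_{X_k}^2\le C\Big(\mathcal Y_k^2+\int_0^T|v|_{k+3/2}^2\,dt\Big).
\end{equation}
\end{lemma}
\begin{proof}
{\bf Step 1: $k=0$.} Subtracting $\cR(d,0)$ reduces the problem to $d=0$. The trace of this lifting is $c(t)A^{-1}N$, and $A^{-1}N\in W^{1,\infty}H^6(\Gamma)$, so the new data are bounded by $C\mathcal Y_0$.

Write $u=A^{-1}w$, with $w$ in the fixed space
\[
\mathcal V=\{w\in H^1(\Omega):\ \div w=0,\ w|_\Gamma\in H^3(\Gamma)\}.
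\]
Apply the Galerkin method in $\mathcal V$ to
\[
\int_\Omega J\Big(u_t\cdot\Psi+\frac\nu2D_\Phi u:D_\Phi\Psi\Big)+\langle v_t,\Psi\rangle+\kappa\langle\Lambda^3v,\Lambda^3\Psi\rangle=\int_\Omega F\cdot\Psi+\langle G,\Psi\rangle,
\]
for $\Psi\in A^{-1}\mathcal V$. Both $u$ and $A^{-1}w_t=u_t+A^{-1}A_tu$ are admissible test functions. The matrix $A^{-1}A_t$ is a bounded multiplier on $H^1(\Omega)$ and on $H^3(\Gamma)$. The inequalities of Korn and Gronwall give
\[
\sup_{[0,T]}\|u\|_\kappa^2+\int_0^T\big(\|u_t\|_0^2+|v_t|_0^2\big)dt\le C\mathcal Y_0^2.
\]
This yields a weak solution, and testing with $u$ shows that it is unique.

By Lemma \ref{l:lift}, $\div_A$ has a right inverse that is bounded from $L^2$ to the norm $\|\cdot\|_\kappa$. Hence there is a unique Lagrange multiplier $q$, and $\|q\|_{L^2L^2}\le C\mathcal Y_0$. Estimate (\ref{stokes}) on $\Phi(t,\Omega)$ gives
\[
\|u\|_{H^2}+\|\nabla q\|_0\le C\big(\|u_t\|_0+\|F\|_0+|v|_{3/2}\big).
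\]
Integration by parts now recovers the boundary equation in (\ref{lin}), and that equation bounds $\kappa|v|_6$.

\noindent{\bf Step 2: induction on $k$.} For $|\alpha|=k$, the pair $(Z^\alpha u,Z^\alpha q)$ solves (\ref{lin}) with differentiated data plus commutators. By Lemma \ref{l:prod},
\begin{multline*}
\|[Z^\alpha,J]u_t\|_0+\|[Z^\alpha,\div]\bS\|_0+\|Z^\alpha\bS-\bS_\Phi(Z^\alpha u,Z^\alpha q)\|_{H^1}\\
+|[Z^\alpha,\rho^{-1}N]\bS|_0+\kappa|[Z^\alpha,\Lambda^6]v|_0\\
+\|[Z^\alpha,\div_A]u\|_{H^1}+\|\partial_t([Z^\alpha,\div_A]u)\|_*\le C\X_{k-1}.
\end{multline*}
Step 1 and the induction hypothesis give (\ref{linest}). To justify the differentiation, replace the outermost $Z_i$ by a difference quotient along its flow, which preserves $\Omega$. The same bounds hold uniformly in the increment. The last integral in (\ref{linest}) is finite because $v\in L^2H^{k+5}$ by the induction hypothesis.
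\end{proof}

\subsection{The regularized problem}
The \emph{$\kappa$-problem} is (\ref{ale}) with (\ref{ale.c}) replaced by
\begin{equation}\label{kappa}
v_t+\kappa\Lambda^6v+\E'(\eta)+\rho^{-1}\bS N=0 .
\end{equation}

\begin{lemma}\label{l:kappa}
Let $|\eta_0-\eta_\circ|_4\le3\delta$ and $\div_{A(0)}u_0=0$. The $\kappa$-problem has a solution in $X_{s-2}(T)$ with $\eta(t)\in\U$, where $T>0$ depends only on $\kappa$ and on a bound for
\[
|\eta_0|_{s+2}+|v_0|_{s+1}+\|u_0\|_{1,s-2}.
\]
If also $\eta_0\in H^{s+5}$, $v_0\in H^{s+3}$ and $u_0\in H^{1,s}$, then, for any $T\le1$, every solution in $X_{s-2}(T)$ with values in $\U$ belongs to $X_s(T)$.
\end{lemma}
\begin{proof}
Constants in this proof may depend on $\kappa$. Take $(\tilde u,\tilde q)$ in the ball of radius $R_1$ of $X_{s-2}(T)$, with $\tilde u(0)=u_0$. Set $\tilde\eta=\eta_0+\int_0^t\tilde v$. Solve (\ref{lin}) for this $\tilde\eta$, with
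\[
F=-\tilde B\cdot\nabla\tilde u,\qquad d=0,\qquad G=-\E'(\tilde\eta).
\]
We have $|\tilde\eta-\eta_0|_{s+4}\le CR_1T^{1/2}$ and, by interpolation, $|\tilde v-v_0|_{s-1/2}\le CR_1T^{1/8}$. So for small $T$, Lemma \ref{l:lin} applies with $m=k=s-2$ and with $M$ independent of $R_1$. By (\ref{conv}), the contribution of $F$ and $G$ to $\mathcal Y_{s-2}$ is at most $C(R_1)T^{1/2}$. The last term of (\ref{linest}) can be absorbed. Thus the ball is mapped into itself if $R_1$ is large and then $T$ is small.

The difference of two images solves (\ref{lin}) with zero initial value. Each term of its data is of one of two kinds. Either it contains $\tilde\eta_1-\tilde\eta_2$, whose norm in $L^\infty H^{s+4}$ carries a factor $T^{1/2}$, or it is bounded uniformly in time. The second case covers the convective term and the term $\partial_t(\tilde A_1-\tilde A_2)\nabla u_2$ in $d_t$. By Lemma \ref{l:prod}, the map has Lipschitz constant $C(R_1)T^{1/2}$, and is a contraction for small $T$.

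Suppose now that a solution lies in $X_k(T)$, with $k\in\{s-2,s-1\}$. Then $\Phi\in W^{1,\infty}H^{k+3}$ and $\eta\in L^\infty H^{k+5}$, so $\E'(\eta)\in L^\infty H^{k+1}$. By (\ref{conv}), $B\cdot\nabla u\in L^2H^{0,k+1}$. Existence and uniqueness in Lemma \ref{l:lin} show that the solution lies in $X_{k+1}(T)$.
\end{proof}

\section{The basic energy inequality}\label{s:energy}
The differentiated equations and the equations for a difference of solutions have a common form. Let $\kappa\ge0$, and let
\[
U\in H^1L^2\cap L^2H^1,\qquad V=U|_\Gamma\in H^1L^2\cap L^2H^3,\qquad Q\in L^2L^2,\qquad \phi\in H^1H^3(\Gamma).
\]
Suppose that
\begin{subequations}\label{sys}
\begin{multline}\label{sys.a}
\int_\Omega J\Big(U_t\cdot\Psi+\frac\nu2D_\Phi U:D_\Phi\Psi\Big)+\langle V_t+\kappa\Lambda^6V+L\phi+\beta n,\Psi\rangle\\
=\int_\Omega Q\div_A\Psi+\ell(\Psi)
\end{multline}
for all $\Psi\in H^1(\Omega)$ with trace in $H^3(\Gamma)$, and that
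\begin{equation}
\div_AU=d_1+d_2,\qquad \phi_t=V+r.
\end{equation}
\end{subequations}
Let $\omega\ge0$ be a constant, and let $\chi\in L^2(0,T)$ satisfy $\chi\ge1+|\eta_{tt}|_3$. Set
\[
e=\|U\|_0+|V|_0+[\phi]_n,\qquad \D=\|U\|_\kappa,\qquad \cH=\chi\,(\omega+e).
\]

\begin{lemma}\label{l:energy}
Assume that
\begin{subequations}\label{H}
\begin{align}
\|d_1\|_*+|r|_0+|\beta|_{-2}&\le M(\omega+|\phi|_{1/2}),\label{H1}\\
\|d_1\|_0+|r|_{1/2}+\sqrt\kappa\,(|r|_3+|\phi|_3)&\le\cH,\label{H2}\\
\|\partial_td_1\|_*+|r_t|_0+|\beta_t|_{-2}&\le\cH+M\D,\label{H3}\\
|\ell(\Psi)|\le\cH\|\Psi\|_\kappa,\qquad \Big|\int_\Omega Qd_2\Big|&\le\cH(\cH+\D).\label{H4}
\end{align}
\end{subequations}
Then
\[
\sup_{[0,T]}e^2+\int_0^T\D^2\,dt\le C\big(e(0)^2+\omega^2\big),
\]
where $C$ depends only on $M$ and $\|\chi\|_{L^2}$.
\end{lemma}
\begin{proof}
We correct $U$ in two ways at once: the term $d_1$ is removed from its divergence, and its trace becomes the multiplier in (\ref{coriolis}). Set
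\[
\Xi=\cR\big(-d_1,\ r+(n_t\cdot\phi)n\big),\qquad \Theta=U+\Xi.
\]
Then
\[
\div_A\Theta=d_2,\qquad \Theta|_\Gamma=\phi_t+(n_t\cdot\phi)n+cA^{-1}N.
\]
Since $\|n_{tt}\|_{L^\infty}\le C\chi$, Lemma \ref{l:lift} and (\ref{H1})--(\ref{H3}) give
\begin{gather*}
\|\Xi\|_0+|\Xi|_0+|c|\le C(\omega+|\phi|_{1/2}),\qquad \|\Xi\|_\kappa\le C\cH,\\
\|\Xi_t\|_0+|\Xi_t|_0\le C(\cH+\D).
\end{gather*}
With $f=n\cdot\phi$, define
\[
Y=\frac12\int_\Omega J|\Theta|^2+\frac12|\Theta|_0^2+\frac12\langle L\phi,\phi\rangle+\langle\beta,f\rangle+C_1\big(|\phi|_0^2+\omega^2\big).
\]
By (\ref{garding}), (\ref{H1}) and $|\phi|_{1/2}^2\le|\phi|_0|\phi|_1$, the quantity $Y$ is comparable to $e^2+\omega^2$ when $C_1$ is large.

Take $\Psi=\Theta$ in (\ref{sys.a}). Writing $U_t=\Theta_t-\Xi_t$, we find
\[
\int_\Omega JU_t\cdot\Theta+\langle V_t,\Theta\rangle\ge\frac12\frac d{dt}\Big(\int_\Omega J|\Theta|^2+|\Theta|_0^2\Big)-C\cH(\cH+\D).
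\]
By Korn's inequality, the terms containing $\nu$ and $\kappa$ are together at least $C^{-1}\D^2-C\cH(\cH+\D)$. By (\ref{coriolis}) and $n\cdot\Theta=f_t+c\,n\cdot A^{-1}N$,
\[
\langle L\phi+\beta n,\Theta\rangle\ge\frac d{dt}\Big(\frac12\langle L\phi,\phi\rangle+\langle\beta,f\rangle\Big)-|\beta_t|_{-2}|f|_2-C(\omega+e)^2 .
\]
The right-hand side of (\ref{sys.a}) is at most $C\cH(\cH+\D)$ by (\ref{H4}). Finally, $\frac d{dt}|\phi|_0^2\le C(\omega+e)^2$. Young's inequality gives
\[
Y'+C^{-1}\D^2\le C\chi^2Y,
\]
and Gronwall's inequality finishes the proof.
\end{proof}

\section{Estimates independent of $\kappa$}\label{s:kappa}
Assume (\ref{data}). Constants now depend on $R$. In Appendix \ref{s:data} we construct, for small $\kappa$, data $(\eta_0^\kappa,u_0^\kappa)$ which satisfy all the hypotheses of Lemma \ref{l:kappa}, converge to $(\eta_0,u_0)$ in $H^{s+1}(\Gamma)\times H^1(\Omega)$, and obey
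\begin{equation}\label{smoothdata}
|\eta_0^\kappa-\eta_\circ|_4\le2\delta,\qquad \N(\eta_0^\kappa,u_0^\kappa)\le C,\qquad \sqrt\kappa\,\big(|\eta_0^\kappa|_{s+3}+|v_0^\kappa|_{s+1}\big)\le1.
\end{equation}
Let $(\eta,u,q)$ solve the $\kappa$-problem with these data. It lies in $X_s(T)$, which justifies the computations below. We work on an interval $[0,T]$ on which
\begin{equation}\label{boot}
\begin{gathered}
|\eta-\eta_0^\kappa|_{s+1/2}\le\delta,\qquad |v-v_0^\kappa|_{s-1/2}\le1,\qquad \sqrt\kappa\,|\eta-\eta_0^\kappa|_{s+3}\le1,\\
\int_0^T\big(\|B\cdot\nabla u\|_{0,s-2}^2+|\E'(\eta)|_{s-2}^2\big)dt\le1 .
\end{gathered}
\end{equation}
Then (\ref{M}) holds, and Lemma \ref{l:lin} with $m=k=s-2$ gives
\begin{equation}\label{low}
\sup_{[0,T]}\big(\|u\|_{1,s-2}^2+\kappa|v|_{s+1}^2\big)+\int_0^T\X^2\,dt\le C.
\end{equation}

\subsection{Extension of $\T$ to the fluid}
Let $\vartheta(z)\ge0$ be a cutoff supported in the collar and equal to $1$ near $\Gamma$. Let $\varrho$ be smooth, positive in $\Omega$, and equal to $z$ near $\Gamma$. With $\cP$ and $\T$ acting in the variable $y$, set
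\[
\bP=\vartheta\cP+\sum_{l=1}^3(\varrho\,\partial_l)^s,\qquad \bT=\vartheta\T+\sum_{l=1}^3(\varrho\,\partial_l)^s .
\]
Both operators have the form $\sum_{|\alpha|\le s}c_\alpha Z^\alpha$, with $c_\alpha$ and $\partial_tc_\alpha$ bounded in $C^4$. Their difference has order $s-1$, and $(\bT w)|_\Gamma=\T(w|_\Gamma)$.

In the variables $(y,\log z)$ the collar is a half-cylinder on which $\bP$ is uniformly elliptic. Summing interior elliptic estimates over unit pieces of it, with weight $z$, and over the rest of $\Omega$, we obtain
\[
\|w\|_{0,s}\le C\big(\|\bP w\|_0+\|w\|_{0,s-1}\big).
\]
We shall apply Lemma \ref{l:energy} with
\[
U=\bT u,\qquad Q=\bP q,\qquad \phi=\T\eta,\qquad r=\T_t\eta,\qquad \omega=1,\qquad \chi=C(1+\X),
\]
and with $\beta$ from Lemma \ref{l:comm}. Use the elliptic estimate for $w=u$ and $w=\partial_lu$, together with (\ref{low}), (\ref{Tell}) and Lemma \ref{l:shape}. This gives
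\begin{equation}\label{equiv}
\N(\eta,u)\le C(1+e),\qquad \|u\|_{1,s}\le C(\D+\X),\qquad e(0)\le C.
\end{equation}
By interpolation we also have
\begin{equation}\label{interp}
\sqrt\kappa\,|v|_{s+2}\le\big(|v|_s\,\kappa|v|_{s+4}\big)^{1/2}\le C(1+e+\X).
\end{equation}

\subsection{The differentiated equations}
We verify (\ref{sys}) and (\ref{H}) in three steps.

\noindent{\bf Step 1: the momentum equation.} Applying $\bT$ to (\ref{ale.a}) gives
\[
JU_t-\div(\bT\bS)=F_1:=J\bT_tu-[\bT,J]u_t+[\bT,\div]\bS-\bT(B\cdot\nabla u).
\]
We estimate $\int F_1\cdot\Psi$ by moving one $Z_i$ onto $\Psi$ and the coefficients. For the second term we use
\[
[Z_iZ^\gamma,J]=Z_i[Z^\gamma,J]+(Z_iJ)Z^\gamma,\qquad |\gamma|\le s-1,
\]
and Lemma \ref{l:prod} with $m=s-1$. By (\ref{conv}) and (\ref{low}),
\begin{align*}
\Big|\int_\Omega F_1\cdot\Psi\Big|&\le C\big(\|u\|_{0,s-1}+\|u_t\|_{0,s-2}+\|\bS\|_{1,s-2}+\|B\cdot\nabla u\|_{0,s-1}\big)\|\Psi\|_{H^1}\\
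&\le C(1+\X)\|\Psi\|_{H^1}.
\end{align*}

Next write $\bT\bS=\bS_\Phi(U,Q)+F_2$. Apart from terms bounded in $L^2$ by $C\|u\|_{0,s}$, the remainder $F_2$ consists of bounded multiples of $Z^\alpha K\,Z^\gamma w$. Here $K$ is bounded in $H^s(\Omega)$, $w$ is $\nabla u$ or $q$, $|\gamma|\le s-1$, and $|\alpha|+|\gamma|\le s$. We put the first factor in $L^\infty$ if $|\alpha|\le s-2$, and the second factor otherwise. Hence $\|F_2\|_0\le C\X$.

\noindent{\bf Step 2: the shell equation.} Apply $\T$ to (\ref{kappa}) and use (\ref{comm}). Then
\begin{gather*}
V_t+\kappa\Lambda^6V+L\phi+\beta n+\rho^{-1}(\T\bS)N=F_3,\\
F_3=\T_tv-\G_1-[\T,\rho^{-1}N]\bS+\kappa[\Lambda^6,\T]v .
\end{gather*}
The first two terms of $F_3$ are bounded in $L^2(\Gamma)$ by $C(1+e)$. The third is bounded in $H^{-1/2}(\Gamma)$ by $C|\bS|_{s-3/2}\le C\X$. The operator $[\Lambda^6,\T]$ has order $s+5$ and maps $H^{s+2}$ boundedly into $H^{-3}$, so (\ref{interp}) controls the last term.

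Testing both equations with $\Psi$ and adding them yields (\ref{sys.a}), with
\[
\ell(\Psi)=\int_\Omega(F_1\cdot\Psi-F_2:\nabla\Psi)+\langle F_3,\Psi\rangle,\qquad |\ell(\Psi)|\le C(1+e+\X)\|\Psi\|_\kappa .
\]
The bounds required of $\beta$ are in Lemma \ref{l:comm}. From (\ref{smoothdata}) and (\ref{boot}),
\[
|r|_{1/2}+\sqrt\kappa\,(|r|_3+|\phi|_3)\le C,\qquad |r_t|_0\le C(1+|v|_s+|v_t|_4)\le C(1+e+\X).
\]

\noindent{\bf Step 3: the divergence.} Applying $\bP$ to (\ref{ale.b}) gives $\div_AU=d_1+d_2$, where
\[
d_1=-(\bP A^k_i)\,\partial_ku^i .
\]
Up to coefficients bounded in $C^1$, the function $d_2$ is a sum of terms $A\,Z^\gamma u$ with $|\gamma|\le s$, and of terms $Z^\alpha A\,Z^\gamma\nabla u$ with $|\alpha|,|\gamma|\le s-1$ and $|\alpha|+|\gamma|\le s$. Estimating as for $F_2$, we get $\|d_2\|_{0,1}\le C(\|u\|_{1,s}+\X)$. Moving one $Z_i$ off $Q$ then gives
\[
\Big|\int_\Omega Qd_2\Big|\le C\|q\|_{0,s-1}\|d_2\|_{0,1}\le C\X(\D+\X).
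\]

For $d_1$ we use (\ref{dest}) with $G=-\bP A$. We have $\|G\|_0\le C$ and
\[
\|G_t\|_0\le C(1+|v|_{s+1/2})\le C(1+\D+\X).
\]
By the Piola identity, $\partial_kG^k_i=[\bP,\partial_k]A^k_i$, which is bounded in $L^2$. Furthermore, $G$ is the sum of bounded multiples of $\nabla^{s+1}E\eta$ and of a function bounded in $H^1$. So (\ref{basic}) and (\ref{ext}) give $\mathfrak m(G)\le C(1+|\eta|_{s+1})$. Therefore
\[
\|d_1\|_*\le C,\qquad \|d_1\|_0\le C\X,\qquad \|\partial_td_1\|_*\le C\D+C(1+\X)(1+e).
\]
This completes the verification of (\ref{H}).

\subsection{A time of existence independent of $\kappa$}
By (\ref{low}), $\|\chi\|_{L^2}\le C$. Lemma \ref{l:energy}, together with (\ref{equiv}), (\ref{interp}) and (\ref{Tell}), gives
\begin{equation}\label{uniform}
\sup_{[0,T]}\N(\eta,u)^2+\int_0^T\big(\|u\|_{1,s}^2+\X^2+\kappa|v|_{s+3}^2\big)dt\le C
\end{equation}
on every interval on which (\ref{boot}) holds.

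We now improve (\ref{boot}). By (\ref{uniform}), the functions $g$, $b$ and $n$ are bounded in $H^s$. Hence so are $W_g$ and $W_b$, while $\Upsilon$ is bounded in $H^{s-1}$. In (\ref{first}), integration by parts places two derivatives on $W_b\,n$, and only one on $W_b\Upsilon n$ and on $W_g\nabla_0\eta$. So $|\E'(\eta)|_{s-2}\le C$. This step needs the extra regularity of the shape. By (\ref{conv}), $\|B\cdot\nabla u\|_{0,s-2}\le C$. The integral in (\ref{boot}) is therefore at most $CT$.

Integration in time gives
\[
|\eta-\eta_0^\kappa|_{s+1/2}+\sqrt\kappa\,|\eta-\eta_0^\kappa|_{s+3}+|v-v_0^\kappa|_{s-2}\le CT^{1/2},
\]
and interpolation gives $|v-v_0^\kappa|_{s-1/2}\le CT^{1/8}$.

Thus there is $T_0>0$, independent of $\kappa$, such that for $T\le T_0$ the bounds (\ref{boot}) imply the same bounds with their right-hand sides halved. By (\ref{boot}) and (\ref{low}), the norms that determine the time of existence in Lemma \ref{l:kappa} stay bounded for each fixed $\kappa$. By continuation, the solution exists on $[0,T_0]$ and satisfies (\ref{uniform}) there.

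\subsection{Weak limits as $\kappa\to0$}
Along a subsequence, the solutions converge weakly or weakly-$*$ in the norms of (\ref{main}). By the theorems of Arzel\`a--Ascoli and Aubin--Lions,
\[
\eta^\kappa\to\eta\ \text{ in }C^1([0,T_0];H^{s-1}),\qquad u^\kappa\to u\ \text{ in }C([0,T_0];L^2)\cap L^2H^1 .
\]
Hence the coefficients of (\ref{ale}) and $\E'(\eta^\kappa)$ converge uniformly, and the stresses converge weakly in $L^2H^1$. Also, $\kappa\Lambda^6v^\kappa\to0$ in $L^\infty L^2$. The limit solves (\ref{ale}), and it satisfies (\ref{main}) by lower semicontinuity.

\section{Uniqueness}\label{s:uniq}
Let $(\eta,u,q)$ and $(\tilde\eta,\tilde u,\tilde q)$ be solutions with values in $\U$ for which the left-hand side of (\ref{main}) is finite. Constants now depend on these two bounds. Set
\[
\phi=\eta-\tilde\eta,\qquad U=u-\tilde u,\qquad Q=q-\tilde q .
\]
Then (\ref{sys}) holds with $\kappa$, $\beta$, $r$ and $d_2$ equal to zero, with $d_1=-(A-\tilde A)^k_i\partial_k\tilde u^i$, and with
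\begin{multline*}
\ell(\Psi)=-\int_\Omega\big[(J-\tilde J)\tilde u_t+B\cdot\nabla U+(B-\tilde B)\cdot\nabla\tilde u\big]\cdot\Psi\\
-\int_\Omega\big[\bS_\Phi(\tilde u,\tilde q)-\bS_{\tilde\Phi}(\tilde u,\tilde q)\big]:\nabla\Psi-\big\langle\E'(\eta)-\E'(\tilde\eta)-L\phi,\Psi\big\rangle .
\end{multline*}
We verify (\ref{H}) with $\omega=0$ and $\chi=C(1+\X+\tilde\X)$.

Let $G=\tilde A-A$. Since $\Phi-\tilde\Phi=E\phi$, the Piola identity and (\ref{ext}) give
\[
\|G\|_0\le C|\phi|_{1/2},\qquad \|G_t\|_0\le C(\D+e),\qquad \mathfrak m(G)\le C|\phi|_1 .
\]
The bounds on $d_1$ follow from (\ref{dest}).

The field $B$ is bounded in $H^{1,2}$ and vanishes on $\Gamma$. Integration by parts therefore gives $|\int(B\cdot\nabla U)\cdot\Psi|\le C\|U\|_0\|\Psi\|_{H^1}$. The other integrals over $\Omega$ are at most $\chi e\|\Psi\|_{H^1}$, by (\ref{basic}), (\ref{ext}) and the bound $\|B-\tilde B\|_0\le Ce$.

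Finally, $\E'$ is a smooth function of the derivatives of $\eta$ up to order four, and $\U$ is convex. Taylor's formula, Sobolev embedding and interpolation give
\[
|\E'(\eta)-\E'(\tilde\eta)-L\phi|_0\le C\|\phi\|_{W^{4,4}(\Gamma)}^2\le C|\phi|_{9/2}^2\le C|\phi|_1|\phi|_8\le Ce .
\]
Lemma \ref{l:energy} now yields $e(t)\le Ce(0)$. If the data agree, then $\eta=\tilde\eta$ and $u=\tilde u$, and (\ref{ale.a}) and (\ref{ale.c}) give $q=\tilde q$. Theorem \ref{t:local} is proved. \qed

\section{Global solutions}\label{s:global}
We prove Theorem \ref{t:global}. By Remark \ref{r:ell}, $\id$ is strongly elliptic. The solutions of Theorem \ref{t:local} are regular enough to be tested with $u$, which gives
\begin{equation}\label{phys}
\frac d{dt}E_{\rm tot}+\frac\nu2\int_\Omega J|D_\Phi u|^2=0 .
\end{equation}

\begin{lemma}\label{l:return}
There is $R_*$ with the following property. Let $R\ge R_*$, and let $T=T(R)$ be given by Theorem \ref{t:local}. There is $\epsilon_0>0$ such that, if (\ref{data}) holds and $E_{\rm tot}(0)\le\epsilon_0$, then at some time in $[T/3,2T/3]$ the state again satisfies (\ref{data}) after a rigid motion.
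\end{lemma}

To deduce the theorem, we may assume $R\ge R_*$. Since $E_{\rm tot}$ does not increase, the lemma can be applied repeatedly. Each application advances time by at least $T/3$, and (\ref{main}) holds for the moved solution on each step. This is the statement of Theorem \ref{t:global}.

\begin{proof}[Proof of Lemma \ref{l:return}]
{\bf Step 1: an inequality for solutions of (\ref{ale}).} Define $U,V,\phi,\beta$ as in Section \ref{s:kappa}. Let $\psi\in L^2H^1\cap H^1_0(0,T;L^2(\Gamma))$ with $n\cdot\psi\in L^2H^2$, and put $\Psi=\cR(0,\psi)$. We claim that
\begin{multline}\label{limit}
\Big|\int_0^T\Big[\langle L\phi,\Psi\rangle+\langle\beta,n\cdot\Psi\rangle-\int_\Omega U\cdot(J\Psi)_t-\langle V,\Psi_t\rangle\Big]dt\Big|\\
\le C(R)\,\|\Psi\|_{L^2H^1(\Omega)},
\end{multline}
where $\langle L\cdot,\cdot\rangle$ is the bounded form in (\ref{garding}).

Suppose first that $\psi\in L^2H^3$. Use $\Psi$ in (\ref{sys.a}) for the $\kappa$-problem, integrate by parts in time, and let $\kappa\to0$. The viscous term and $\ell$ give the right-hand side of (\ref{limit}). The term containing $\kappa$ tends to zero. So does the pressure term, which is at most
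\[
C\|q^\kappa\|_{0,s-1}\|(A^\kappa-A)^k_i\partial_k\Psi^i\|_{0,1}.
\]
The other terms converge by (\ref{uniform}).

A general $\psi$ is approximated by $\Pi K_\epsilon\psi+nK_\epsilon(n\cdot\psi)$, where $K_\epsilon=(1+\epsilon^2\Lambda^2)^{-2}$. These fields converge to $\psi$ in $L^2H^1\cap H^1L^2$, and their normal components converge in $L^2H^2$. This proves (\ref{limit}).

\noindent{\bf Step 2: compactness.} Take a sequence of solutions whose data satisfy (\ref{data}) and whose initial energies tend to zero. It suffices to show that the conclusion of the lemma holds for all late terms of a subsequence. We omit the index of the sequence.

By (\ref{phys}) and $W\ge0$, the functions $u$ and $v$ tend to zero in $L^\infty L^2$. Interpolating with (\ref{main}), we get
\begin{equation}\label{usmall}
\int_0^T\big(\|u\|_{0,s}^2+\|u\|_{1,s-2}^2+|v|_s^2\big)dt\to0 .
\end{equation}
Along a subsequence, $\eta$ converges in $C([0,T];H^{s+1/2})$ to a time-independent $\eta_\infty$ with $\E(\eta_\infty)=0$. The fundamental forms of $\eta_\infty$ are therefore $\bar g$ and $\bar b$. By the uniqueness part of Bonnet's theorem, $O\eta_\infty=\id$ for some rigid motion $O$.

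\noindent{\bf Step 3: convergence at the top order.} Let $\phi_\infty$ be the smooth field $\T\eta$ computed for $\eta=\eta_\infty$, and set $\psi_1=\phi-\phi_\infty$. Then $\psi_1\to0$ in $L^\infty H^{1/2}$, while $[\psi_1]_n$ and $|\partial_t\psi_1|_0$ stay bounded. By interpolation, $n\cdot\psi_1\to0$ in $L^\infty H^1$.

Choose $0\le\theta\in C_c^\infty(0,T)$ with $\theta=1$ on $[T/3,2T/3]$, and take $\psi=\theta\psi_1$ in (\ref{limit}). By Lemma \ref{l:lift}, the right-hand side and the function $c(t)$ tend to zero. The terms containing $U$ and $V$ tend to zero by (\ref{usmall}). The term containing $\beta$ tends to zero because $|\beta|_{-1}$ is bounded. Since $L\phi_\infty$ is bounded in $L^2(\Gamma)$, we conclude that
\[
\int_0^T\theta\,\langle L\psi_1,\psi_1\rangle\,dt\to0 .
\]
By (\ref{garding}) and (\ref{usmall}), there are times in $[T/3,2T/3]$ along which
\[
[\phi-\phi_\infty]_n+\|u\|_{0,s}+\|u\|_{1,s-2}+|v|_s\to0 .
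\]

The quantity $[\T\eta]_n$ is invariant under rigid motions. Along these times it therefore tends to its value at $\eta=\id$. Moreover, $O\eta\to\id$ in $H^{s+1/2}$. So we may apply Lemma \ref{l:shape} to $O\eta$ with $M=|\id|_{s+1/2}+1$, which does not depend on $R$. It follows that the size $\N$ of the moved state is eventually at most a constant $R_*$ independent of $R$. Eventually we also have $|O\eta-\id|_4\le\delta$. This proves the lemma.
\end{proof}

\appendix
\section{Smoothing of the initial data}\label{s:data}
We construct the data used in Section \ref{s:kappa}.

\subsection{The shell}
Let $K_\epsilon=S_\epsilon^2$, where $S_\epsilon=(1+\epsilon^2\Lambda^2)^{-1}$, and put $\eta^\epsilon=K_\epsilon\eta_0\in H^{s+5}$. Then $\eta^\epsilon\to\eta_0$ in $H^{s+1}$. We must bound $|b^\epsilon|_s$. Write
\[
n^\epsilon\cdot\Lambda^s\eta^\epsilon=(n^\epsilon-n_0)\cdot\Lambda^s\eta^\epsilon+[n_0^T,K_\epsilon]\Lambda^s\eta_0+K_\epsilon(n_0\cdot\Lambda^s\eta_0).
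\]
The first term is bounded in $H^2$, because $\|n^\epsilon-n_0\|_{L^\infty}\le C\epsilon$ and $|\eta^\epsilon|_{s+2}\le C/\epsilon$. The second is bounded in $H^2$, because
\[
[n_0,S_\epsilon]=\epsilon^2S_\epsilon[\Lambda^2,n_0]S_\epsilon
\]
maps $H^1$ to $H^2$ uniformly in $\epsilon$. The third is bounded in $H^2$ by Lemma \ref{l:shape}. The same lemma then gives $|b^\epsilon|_s\le C$.

\subsection{The fluid}
Let $\mathcal W$ be the space with norm $\|w\|_{0,s}+\|w\|_{1,s-2}+|w|_s$. The matrices $A(0)$ and $(A^\epsilon)^{-1}$ are bounded in $H^s(\Omega)$, and by (\ref{ext}) their traces are bounded in $H^s(\Gamma)$. Hence they are bounded multipliers on $\mathcal W$. In particular, $w_0=A(0)u_0$ belongs to $\mathcal W$, and it is divergence free.

Let $\varphi_\sigma$ be the time-one flow of $\sum\sigma_iZ_i$, and let $\mathsf k_\epsilon$ be a standard mollifier in the variable $\sigma$. Define
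\[
w^\epsilon=\int\mathsf k_\epsilon(\sigma)\,\det(\nabla\varphi_\sigma)\,(\nabla\varphi_\sigma)^{-1}\,(w_0\circ\varphi_\sigma)\,d\sigma .
\]
The fields $w^\epsilon$ are divergence free and bounded in $\mathcal W$, and they converge to $w_0$ in $H^1$.

We have $\partial_{\sigma_i}(w_0\circ\varphi_\sigma)=Z_i^\sigma(w_0\circ\varphi_\sigma)$, where the $Z_i^\sigma$ are smooth fields tangent to $\Gamma$ and $Z_i^0=Z_i$. For small $\sigma$ they still generate all such fields. So each $Z_i$ falling on $w_0\circ\varphi_\sigma$ can be converted into $\sigma$-derivatives and integrated by parts. Thus $w^\epsilon\in H^{1,k}$ for every $k$.

The field $u^\epsilon=(A^\epsilon)^{-1}w^\epsilon$ lies in $H^{1,s+3}$, satisfies $\div_{A^\epsilon}u^\epsilon=0$, is bounded in $\mathcal W$, and converges to $u_0$ in $H^1$. Finally, take $(\eta_0^\kappa,u_0^\kappa)=(\eta^\epsilon,u^\epsilon)$, with $\epsilon=\epsilon(\kappa)$ tending to zero slowly enough that (\ref{smoothdata}) holds.

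\end{document}
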